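\documentclass[a4paper,11pt,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools,hyperref}
\usepackage[left=2.5cm,right=2.5cm,top=2.6cm,bottom=2.6cm]{geometry}
\setenumerate{label=(\roman*)}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\UO}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\title{Random characters, cost and $L^2$-dimension}
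\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countable group with the Haagerup property and let $k$ be a field. We define the cost of a $kG$-module as the infimal density of a $G$-invariant random $k$-spanning set. We prove that cost is a Sylvester module rank function on $kG$, and that it equals the $L^2$-dimension when $k\subseteq\CC$.

It follows that every infinite group with the Haagerup property has cost $1+b_1^{(2)}$. This answers a question of Gaboriau for these groups and gives a combinatorial formula for their Thurston norm. We also prove that groups with the Haagerup property satisfy L\"uck's Determinant Conjecture, Kaplansky's Direct Finiteness Conjecture over every field, and Gottschalk's Surjunctivity Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group and let $\phi\colon G\to\ZZ$ be an epimorphism. The \emph{Thurston map} assigns to $\phi$ the value
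\[
\|\phi\|_T:=b_1^{(2)}(\ker\phi).
\]
For admissible $3$-manifolds this is the Thurston norm \cite{FL19}, and so it is the solution of a combinatorial minimization problem. Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite{JKS26} obtained a similar description for torsion-free virtually (finitely generated free)-by-cyclic groups, in terms of splittings dual to $\phi$. Their proof passes through characteristic $2$, where the role of the $L^2$-dimension is played by the dimension over a division ring containing $\FF_2G$.

This points to two general questions. Is the $L^2$-dimension of a module the solution of a combinatorial minimization problem? Does it have a canonical analogue over an arbitrary field? Division rings can only give a partial answer to the second question. They need not exist even when the group algebra is a domain \cite{MD26}, and in positive characteristic the existence of Hughes-free division rings for locally indicable groups is open \cite{FGS26}.

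We answer both questions for groups with the \emph{Haagerup property}, that is, groups with a metrically proper isometric action on a Hilbert space. This class is closed under subgroups and under extensions with amenable quotient. It contains the amenable groups, the virtually free-by-cyclic groups, the Coxeter groups and the discrete subgroups of $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ \cite{CCJJV01}, the groups acting properly on CAT(0) cube complexes \cite{NR97}, and Thompson's groups $F$, $T$ and $V$ \cite{Far03}.

Let $k$ be a field and $M$ a countably generated $kG$-module. Given a countable set $I$ and a random subset $X\subseteq G\times I$ with $G$-invariant law, the \emph{density} of $X$ is
\[
\dens(X):=\sum_{i\in I}\PP\bigl((1,i)\in X\bigr).
\]
We say that $X$ \emph{spans} $M$, with respect to a family $(m_i)_{i\in I}$ in $M$, if almost surely the vectors $gm_i$ with $(g,i)\in X$ span $M$ over $k$. The \emph{cost of $M$}, denoted $\cost(M)$, is the infimum of $\dens(X)$ over all such families and spanning sets. If $k\subseteq\CC$, the \emph{$L^2$-dimension} of $M$ is
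\[
\beta_0^G(M):=\dim_{\UO(G)}\bigl(\UO(G)\otimes_{kG}M\bigr),
\]
where $\UO(G)$ is the algebra of affiliated operators. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a countable group with the Haagerup property and let $k$ be a field.
\begin{enumerate}
\item On finitely presented $kG$-modules, cost is a Sylvester module rank function. Moreover, $\cost(kG/kGa)<1$ for every $0\ne a\in kG$.
\item If $k\subseteq\CC$, then for every countably generated $kG$-module $M$,
\[
\cost(M)=\beta_0^G(M),
\]
and the infimum can be computed using any one countable generating family of $M$.
\end{enumerate}
\end{theorem}

The name comes from the cost of a group \cite{Gab00}, which is the infimum of half the expected degree of an invariant random connected graph with vertex set $G$ (see \cite{HP20} for this formulation). Gaboriau \cite{Gab02} proved that $\cost(G)\ge 1+b_1^{(2)}(G)$ for infinite $G$ and asked whether equality holds. It holds for treeable groups \cite{Gab02} and for Kazhdan groups \cite{HP20}; see \cite{DS26} for recent work on few-relator random groups. Applying Theorem~\ref{main} to the augmentation ideal, we obtain the following.

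\begin{corollary}\label{groupcost}
If $G$ is a countably infinite group with the Haagerup property, then
\[
\cost(G)=1+b_1^{(2)}(G).
\]
\end{corollary}

No finite generation is needed here, so the result applies to kernels of characters.

\begin{corollary}\label{thurston}
Let $G$ be a finitely generated group with the Haagerup property. For every epimorphism $\phi\colon G\to\ZZ$ with infinite kernel,
\[
\|\phi\|_T=\cost(\ker\phi)-1.
\]
\end{corollary}

This interpretation of the Thurston map differs from the splitting complexity of \cite[Problem~1]{JKS26}, and we do not settle that problem for groups with the Haagerup property.

Our second theorem concerns integral matrices. For a matrix $A$ over $\ZZ G$, let $\mu_{A^*A}$ be the spectral measure of $A^*A$. The group $G$ satisfies the \emph{Determinant Conjecture} \cite[Chapter~13]{Luc02} if the Fuglede--Kadison determinant of every such matrix is at least $1$, that is,
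\[
\int_{(0,\infty)}\log\lambda\;d\mu_{A^*A}(\lambda)\ge0.
\]
This is the standard input for L\"uck approximation and for the homotopy invariance of $L^2$-torsion. Elek and Szab\'o proved it for sofic groups \cite{ES05}.

\begin{theorem}\label{determinant}
Every countable group with the Haagerup property satisfies the Determinant Conjecture.
\end{theorem}

The rank function of Theorem~\ref{main} has several further algebraic consequences.

\begin{corollary}\label{algebra}
Let $G$ be a countable group with the Haagerup property, $k$ a field and $M$ a finitely generated $kG$-module.
\begin{enumerate}
\item The ring $kG$ is stably finite: if $A,B\in\Mat_n(kG)$ and $AB=1$, then $BA=1$.
\item The number $\beta_0^G(\CC\otimes_kM)$ is the same for all embeddings $k\hookrightarrow\CC$.
\item If $V$ is a $kG$-module of finite $k$-dimension, then $\cost(M\otimes_kV)=\dim_kV\cdot\cost(M)$ for the diagonal action.
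\item If $G$ is finitely generated and $L\le G$, then the cost of $\ker(k[G/L]\to k)$ does not depend on $k$.
\end{enumerate}
\end{corollary}

For sofic groups, (i) is proved in \cite{ES04} and (ii) in \cite{Jai19}; for locally indicable groups, (ii) is proved in \cite{JL20}. When $k=\CC$, item (iii) answers L\"uck's question on twisted $L^2$-Betti numbers \cite{Luc18} for $G$. That question was answered for sofic groups in \cite{BJ22} and for locally indicable groups in \cite{KS24}. The modules in (iv) are the ones whose dimensions over $\FF_2$ and $\QQ$ are compared in \cite{JKS26}.

The method is not limited to linear algebra. It also gives the following statements, which for sofic groups are due to Gromov and Weiss \cite{Gro99,Wei00} and to Bowen \cite{Bow10}, respectively.

\begin{theorem}\label{dynamics}
Let $G$ be a countable group with the Haagerup property.
\begin{enumerate}
\item For every finite set $\mathcal A$, every injective continuous $G$-map $\mathcal A^G\to\mathcal A^G$ is surjective.
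\item If two Bernoulli shifts over $G$ with finite bases are measurably isomorphic, then their bases have the same Shannon entropy.
\end{enumerate}
\end{theorem}

Let us describe the approach. A character $\phi$ orders the translates of the generators of a module by height, and one can compute dimensions by eliminating leading terms. This is how the Thurston map is identified with the thickness of a polytope in \cite[Section~4]{JKS26}. The leading coefficients, however, lie in a ring attached to $\ker\phi$, which may be as complicated as $G$. We replace $\phi$ by a random function with invariant increments and no ties, so that the leading coefficients lie in $k$. The difficulty is now that infinitely many distant elements have almost the same height. The Haagerup property allows us to raise or lower all distant elements at once while barely changing the law of the heights (Proposition~\ref{key}). We deduce that their contribution is negligible, and the remaining local changes cancel by mass transport. We use no finite approximations of $G$, no orderability, and no form of the Atiyah Conjecture.

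Several ingredients have precedents. Entropy relative to a random past goes back to Kieffer \cite{Kie75}; see also \cite{AMR21}. For the augmentation ideal, our random basis is a free minimal spanning forest \cite{LPS06} with dependent labels. The perturbation argument is in the spirit of Aizenman and Wehr \cite{AW90}, and the use of slowly varying heights resembles spatial coupling in coding theory \cite{KRU11}. The relation between entropy and determinants for sofic groups is due to Hayes \cite{Hay16}.

\smallskip

Section~\ref{sec:prelims} collects the background. In Section~\ref{sec:characters} we construct the random heights and prove the perturbation estimate. In Section~\ref{sec:rank} we use them to define the mean rank of an invariant polymatroid and show that it does not depend on the generators. Theorem~\ref{main} and Corollaries~\ref{groupcost} and~\ref{thurston} are proved in Section~\ref{sec:cost}, and Theorem~\ref{determinant} in Section~\ref{sec:det}. Section~\ref{sec:applications} contains the proofs of Corollary~\ref{algebra} and Theorem~\ref{dynamics}.

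\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
All groups are countable and all modules are left modules. Unless we say otherwise, $I$ is a finite set and $E=G\times I$, with $G$ acting by left multiplication. We write $e_i=(1,i)$, and $E_J=G\times J$ for $J\subseteq I$. The standard basis of $\ell^2(E)$ is $(\delta_e)_{e\in E}$.

\subsection{The Haagerup property}
Suppose that $G$ acts isometrically and metrically properly on a Hilbert space, and put $\ell(g)=\|g\cdot0\|$. Then $\ell$ is symmetric and subadditive, and its sublevel sets are finite. The distance in a Hilbert space is of negative type, so by Schoenberg's theorem $\exp(-u\ell)$ is positive definite for every $u>0$ (see \cite{CCJJV01}).

\subsection{Sylvester rank functions and \texorpdfstring{$L^2$}{L2}-dimension}
A \emph{Sylvester module rank function} on a ring $R$ is a non-negative real function $\dim$ on finitely presented $R$-modules that is additive on direct sums, has $\dim R=1$, and satisfies
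\[
\dim M_3\le\dim M_2\le\dim M_1+\dim M_3
\]
whenever $M_1\to M_2\to M_3\to0$ is exact.

The function $\dim_{\UO(G)}$ is defined on all $\UO(G)$-modules. It is additive on short exact sequences, and the dimension of a directed union of submodules is the supremum of their dimensions \cite[Theorem~8.29]{Luc02}. If $k\subseteq\CC$ and $M$ is a $kG$-module with $n$ generators and finitely many relations, then $\beta_0^G(M)$ is $n$ minus the von Neumann rank of the presentation matrix.

\subsection{Invariant random objects}\label{sec:random}
A random object is \emph{invariant} if its law is $G$-invariant. Objects used together are always jointly invariant. For an invariant random function $m\colon E\times E\to[0,\infty)$, invariance gives the \emph{mass transport principle}
\begin{equation}\label{MTP}
\sum_{i\in I}\EE\sum_{x\in E}m(e_i,x)=\sum_{i\in I}\EE\sum_{x\in E}m(x,e_i).
\end{equation}

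Uniformly bounded invariant random operators on $\ell^2(E)$ can be regarded as matrices over a crossed product $L^\infty(\Omega)\rtimes G$, where $G$ preserves a probability measure on $\Omega$. This algebra has the faithful finite trace $\tr L=\sum_i\EE\langle L\delta_{e_i},\delta_{e_i}\rangle$. In particular, an invariant random isometry of $\ell^2(E)$ is almost surely unitary. The dimension of an invariant random closed subspace $V$ is the trace of its orthogonal projection. Thus $\dim\ell^2(X)=\dens(X)$. Polar decomposition gives
\begin{equation}\label{nullity}
\dim V=\dim(V\cap\ker L)+\dim\overline{LV}
\end{equation}
for every uniformly bounded invariant random operator $L\colon\ell^2(G\times I)\to\ell^2(G\times I')$.

\subsection{Polymatroids}
By a \emph{polymatroid} on $E$ we mean a $G$-invariant real function $\rho$ on the finite subsets of $E$ that vanishes on $\emptyset$, is increasing, and satisfies
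\[
\rho(X\cup Y)+\rho(X\cap Y)\le\rho(X)+\rho(Y).
\]
We need two examples. Given finite-dimensional subspaces $V_i$ of a $kG$-module, we may take $\rho(X)=\dim_k\sum_{(g,i)\in X}gV_i$. Given an invariant process $(x_e)_{e\in E}$ with finitely many values, we may take the Shannon entropy $\rho(X)=\Ent(x_e:e\in X)$.

For $e\in E$ and an arbitrary subset $P\subseteq E$, put
\[
\rho(e\mid P):=\inf\{\rho(X\cup\{e\})-\rho(X): X\subseteq P\text{ finite}\}.
\]
This is a Borel function of $P$ with values in $[0,\rho(\{e\})]$. It is decreasing in $P$ and continuous along increasing unions. We also have
\begin{equation}\label{symmetry}
\rho(e\mid Q)-\rho(e\mid Q\cup\{x\})=\rho(x\mid Q)-\rho(x\mid Q\cup\{e\}).
\end{equation}
Indeed, this is immediate for finite $Q$, and the general case follows by passing to the limit.

\section{Random characters}\label{sec:characters}

From now on, $G$ has the Haagerup property. In this section we construct the heights and prove the estimate on which the rest of the paper depends.

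\subsection{Construction of the heights}
A \emph{random character} is a random function $\xi\colon G\to\RR$ whose family of increments $(\xi(g)-\xi(y))_{g,y\in G}$ is invariant. The deterministic examples are the homomorphisms to $\RR$, up to additive constants.

\begin{lemma}\label{gaussian}
There exist a random character $\xi$, a left-invariant metric $d$ on $G$, a summable function $p\colon G\to(0,1]$ and functions $\varphi_n\colon G\to[0,1]$, for $n\ge1$, with the following properties.
\begin{enumerate}
\item Each $\varphi_n$ vanishes at infinity, and $\varphi_n\to1$ pointwise.
\item For $s\in\RR$, the laws of $\xi$ and $\xi-s(1-\varphi_n)$ are at total variation distance at most $|s|/n$.
\item For $g,y\in G$ and $a\in\RR$, we have $\PP\bigl(\xi(y)+d(g,y)\le\xi(g)+a\bigr)\le\exp(a)\,p(g^{-1}y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\varphi_n=\exp(-\ell/(2n^4))$ satisfy (i). Let $\zeta_1,\zeta_2,\dots$ be independent centred Gaussian processes on $G$, where $\zeta_n$ has covariance $\varphi_n(g^{-1}y)$, and put
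\[
\xi(g)=\sum_{n\ge1}n\bigl(\zeta_n(g)-\zeta_n(1)\bigr).
\]
We have $\sum_n2n^2(1-\varphi_n)\le\ell\sum_nn^{-2}\le2\ell$. Hence the series converges almost surely, $\xi$ is a random character, and $\xi(g)-\xi(y)$ is a centred Gaussian of variance at most $2\ell(g^{-1}y)$.

The standard Gaussian $\zeta_n(1)$ is independent of the process $\zeta_n-\zeta_n(1)\varphi_n$. Adding $s/n$ to the former while keeping the latter fixed changes their joint law by at most $|s|/n$ in total variation. It replaces $\xi$ by $\xi-s(1-\varphi_n)$, which proves (ii).

Choose generators $g_1,g_2,\dots$ of $G$, give $g_j^{\pm1}$ the weight $j+2$, and let $\ell_0$ be the resulting word length. Since $\sum_j2\exp(-j-2)<1$, the function $p=\exp(-\ell_0)$ is summable. Put $d(g,y)=(\ell+\ell_0)(g^{-1}y)$. As $\EE\exp(\xi(g)-\xi(y))\le\exp\ell(g^{-1}y)$, Markov's inequality gives (iii).
\end{proof}

We fix these data. We will need bounded increments, so we replace $\xi$ by
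\[
h(g):=\min_{y\in G}\bigl(\xi(y)+d(g,y)\bigr).
\]
By (iii) and the Borel--Cantelli lemma, the minimum is almost surely attained. Thus $h$ is a random character, and
\begin{equation}\label{lipschitz}
|h(g)-h(y)|\le d(g,y)\qquad\text{for all }g,y\in G.
\end{equation}

Let $U=(U_e)_{e\in E}$ be independent uniform variables on $[0,1]$, independent of $\xi$. An \emph{offset} is a uniformly bounded invariant random function $t\colon E\to\RR$ that is independent of $(\xi,U)$. The \emph{height} and the \emph{past} of $e=(g,i)$ are
\[
H_t(e):=h(g)+U_e+t(e)\qquad\text{and}\qquad P_t(e):=\{x\in E:H_t(x)<H_t(e)\}.
\]
Almost surely, all heights are distinct. We omit the subscript when $t=0$.

\subsection{Moving the distant elements}
Let $F=F^{-1}$ be a finite subset of $G$ containing $1$. We call $(g,i)$ and $(y,j)$ \emph{close} if $g^{-1}y\in F$, and \emph{distant} otherwise. For $s\in\RR$, define
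\[
P_t^{F,s}(e):=\{x\text{ close to }e: H_t(x)<H_t(e)\}\cup\{x\text{ distant from }e:H_t(x)<H_t(e)+s\}.
\]
This set increases with $s$ and equals $P_t(e)$ for $s=0$.

\begin{proposition}\label{key}
For all $\eta,S>0$ there is a set $F$ as above such that
\[
\EE\bigl|\rho(e\mid P_t^{F,s}(e))-\rho(e\mid P_t(e))\bigr|\le\eta\,|s|\,\rho(\{e\})
\]
for every polymatroid $\rho$ on $E$, every offset $t$, every $e\in E$ and every $s\in[-S,S]$.
\end{proposition}

\begin{proof}
By invariance, we may assume that $e=e_i$. We condition on $t$, and assume that $s\neq0$. Put
\[
Y(g)=\{y\in G:\xi(y)+d(g,y)\le\xi(g)+2S\}.
\]
Using dominated convergence, choose $n$ such that
\begin{equation}\label{choice}
\frac2n+2\exp(2S)\sum_{y\in G}p(y)\bigl(1-\varphi_n(y)\bigr)\le\frac\eta2.
\end{equation}
Call $g$ \emph{exceptional} if $Y(g)$ meets the finite set $\{\varphi_n>1/2\}$. By Lemma~\ref{gaussian}(iii), the expected number of exceptional elements is finite. Choose $F$ so that the number $\nu$ of exceptional elements outside $F$ satisfies $|I|\,\EE\nu\le\eta/2$. These choices do not depend on $\rho$, $t$, $i$ or $s$.

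Let $\xi'=\xi-2s(1-\varphi_n)$, define $h'$ from $\xi'$ as $h$ was defined from $\xi$, and write
\[
h'(g)=h(g)-s\,a(g).
\]
The function $\xi'-\xi$ takes values in an interval of length at most $2S$. Hence the minima defining $h(g)$ and $h'(g)$ are both attained in $Y(g)$. It follows that $a(g)$ lies between the least and the greatest value of $2(1-\varphi_n)$ on $Y(g)$. In particular, $a\ge0$, and $a(g)\ge1$ unless $g$ is exceptional. Moreover, $\EE a(1)$ is bounded by the second term in \eqref{choice}.

Now change $U$ to $U'$ as follows. Add $s\,a(1)$ to $U_e$, and subtract $s$ from $U_{(g,j)}$ for every exceptional $g\notin F$ and every $j\in I$. Shifting a uniform variable on $[0,1]$ by $b$ changes its law by at most $|b|$ in total variation, and our shifts depend only on $\xi$. Comparing $(\xi',U')$ first with $(\xi',U)$ and then with $(\xi,U)$, we see that the laws of $(\xi',U')$ and $(\xi,U)$ are at distance at most
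\[
|s|\bigl(\EE a(1)+|I|\,\EE\nu+2/n\bigr)\le\eta|s|.
\]
Let $H'$ be the height function defined by $(\xi',U',t)$, and let $P'$ be the corresponding past of $e$. Then
\begin{equation}\label{TV}
\bigl|\EE\rho(e\mid P')-\EE\rho(e\mid P_t(e))\bigr|\le\eta|s|\rho(\{e\}).
\end{equation}

By construction, $H'=H_t-sb$ for a function $b\ge0$ such that $b(e)=0$ and $b\ge1$ on the elements distant from $e$. Therefore
\[
P_t(e)\subseteq P_t^{F,s}(e)\subseteq P'\quad\text{if }s>0,\qquad P'\subseteq P_t^{F,s}(e)\subseteq P_t(e)\quad\text{if }s<0.
\]
Since $\rho(e\mid\cdot)$ is decreasing, the result follows from \eqref{TV}.
\end{proof}

\section{The mean rank of a polymatroid}\label{sec:rank}

For a polymatroid $\rho$ on $E$ and an offset $t$, put
\[
r_t(\rho):=\sum_{i\in I}\EE\,\rho(e_i\mid P_t(e_i)).
\]
We call $r(\rho):=r_0(\rho)$ the \emph{mean rank} of $\rho$. If $G$ is finite, the increments of $\rho$ telescope along any order of $E$, and $r_t(\rho)=\rho(E)/|G|$. The next theorem replaces this telescoping for infinite groups.

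\begin{theorem}\label{invariance}
For every polymatroid $\rho$ and every offset $t$, we have $r_t(\rho)=r(\rho)$.
\end{theorem}

\begin{proof}
After rescaling, we may assume that $\rho(\{e\})\le1$ for all $e$. Fix $\eta>0$ and let $F$ be given by Proposition~\ref{key} with $S=1$. Let $t_1$ and $t_2$ be constant multiples of $t$ with $|t_1-t_2|\le\eps\le1/4$, and put $s=4\eps$. We write $H_j$ and $P_j$ for the heights and pasts with offset $t_j$. The difference between the heights of two elements changes by at most $2\eps$ on passing from $H_1$ to $H_2$.

Call an ordered pair $(e,x)$ of close elements a \emph{swap} if $H_1(e)<H_1(x)$ and $H_2(x)<H_2(e)$. For a swap, let $Q$ be the set of elements that are lower than both $e$ and $x$ for both height functions, and let $m(e,x)\ge0$ be the common value of the two sides of \eqref{symmetry}. Put $m(e,x)=0$ for all other pairs. Define
\begin{align*}
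D(e)&=\rho(e\mid P_1(e))-\rho(e\mid P_2(e))-\sum_{x\in E}\bigl(m(e,x)-m(x,e)\bigr),\\
\omega(e)&=\sum_{j=1}^2\Bigl(\rho(e\mid P_j^{F,-s}(e))-\rho(e\mid P_j^{F,s}(e))\Bigr).
\end{align*}
Finally, call $e$ \emph{crowded} if at least two elements $x\ne e$ close to $e$ satisfy $\min_j|H_j(x)-H_j(e)|\le s$.

\begin{claim}
If $e$ is not crowded, then $|D(e)|\le\omega(e)$.
\end{claim}

\begin{proof}
If $e$ belongs to no swap, then both $P_1(e)$ and $P_2(e)$ lie between $P_1^{F,-s}(e)$ and $P_1^{F,s}(e)$, and the claim follows.

Suppose that $(e,x)$ is a swap. Then $|H_j(x)-H_j(e)|\le2\eps$. Since $e$ is not crowded, every element $z\notin\{e,x\}$ close to $e$ satisfies $|H_j(z)-H_j(e)|>s$ for $j=1,2$. In particular, $e$ belongs to no other swap. If $z$ lies in $P_1^{F,-s}(e)$ or in $P_2^{F,-s}(e)\setminus\{x\}$, it follows that
\[
H_1(z)<H_1(e)-2\eps<H_1(x)-2\eps,
\]
and so $z\in Q$. Thus
\[
P_1^{F,-s}(e)\subseteq Q\subseteq P_1(e)\qquad\text{and}\qquad P_2^{F,-s}(e)\subseteq Q\cup\{x\}\subseteq P_2(e).
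\]
Hence $m(e,x)=\rho(e\mid Q)-\rho(e\mid Q\cup\{x\})$ differs from $\rho(e\mid P_1(e))-\rho(e\mid P_2(e))$ by at most $\omega(e)$.

If $(x,e)$ is a swap, we exchange $t_1$ and $t_2$ and apply the previous case. By \eqref{symmetry}, this only changes the sign of $D(e)$.
\end{proof}

By Proposition~\ref{key}, $\EE\omega(e)\le4\eta s$. The variables $U_x$ are independent and uniform, so $e$ is crowded with probability at most $(4s|F||I|)^2$. Moreover, we always have $|D(e)|\le1+|F||I|$. Using \eqref{MTP} to cancel the terms involving $m$, we obtain
\[
|r_{t_1}(\rho)-r_{t_2}(\rho)|=\Bigl|\sum_{i\in I}\EE D(e_i)\Bigr|\le16|I|\eta\eps+C\eps^2,
\]
where $C$ depends only on $F$ and $I$. Apply this to consecutive terms of $0,t/N,2t/N,\dots,t$ and let $N\to\infty$. We get $|r_t(\rho)-r(\rho)|\le16|I|\eta\|t\|_\infty$, and $\eta$ was arbitrary.
\end{proof}

For $J\subseteq I$, let $\rho_J$ be the restriction of $\rho$ to $E_J$, and put
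\[
r(\rho\mid J):=\sum_{i\notin J}\EE\,\rho(e_i\mid E_J\cup P(e_i)).
\]
We say that $J$ \emph{generates} $\rho$ if for each $i\in I$ there is a finite set $X_i\subseteq E_J$ with $\rho(e_i\mid X_i)=0$.

\begin{corollary}\label{rules}
Let $\rho$ be a polymatroid on $E$ and let $J\subseteq I$.
\begin{enumerate}
\item We have $r(\rho)\le r(\rho_J)+r(\rho\mid J)$.
\item If $J$ generates $\rho$, then $r(\rho)=r(\rho_J)$.
\item If $\rho(\{e\})\le c$ for all $e$ and $r(\rho)=c|I|$, then $\rho(X)=c|X|$ for all finite $X\subseteq E$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i) and (ii), compute $r(\rho)$ with the offset $t$ that is $0$ on $E_J$ and equal to a constant $\tau$ elsewhere. The terms with $i\in J$ add up to at most $r(\rho_J)$. For $i\notin J$, the set $P_t(e_i)$ increases to $E_J\cup P(e_i)$ as $\tau\to\infty$. This proves (i).

In (ii), by \eqref{lipschitz} we can choose $\tau$ such that $gX_i\subseteq P_t(ge_i)$ for all $g\in G$ and $i\notin J$. Then the terms with $i\notin J$ vanish. If $e\in E_J$, then $P_t(e)$ contains $gX_i$ whenever it contains $ge_i$ with $i\notin J$. Adding $ge_i$ to a finite set containing $gX_i$ does not change the value of $\rho$. Hence $\rho(e\mid P_t(e))=\rho(e\mid P(e)\cap E_J)$, which proves (ii).

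In (iii), almost surely $\rho(e\mid P(e))=c$ for all $e$. Fix such an outcome, and add the elements of $X$ one at a time in order of height. Each step increases $\rho$ by exactly $c$.
\end{proof}

\section{The cost of a module}\label{sec:cost}

In this section we prove Theorem~\ref{main}. Let $M$ be a $kG$-module with a finite generating family $(m_i)_{i\in I}$. When speaking of spans, we identify $(g,i)\in E$ with $gm_i$. Let $\rho(X)$ be the $k$-dimension of the span of $X$. Then $\rho(e\mid P)$ is $0$ if $e$ lies in the span of $P$, and $1$ otherwise. Applying Corollary~\ref{rules}(ii) to the disjoint union of two generating families, we see that
\[
r(M):=r(\rho)
\]
does not depend on the generators.

\subsection{Cost and mean rank}

\begin{lemma}\label{lower}
If $M$ is finitely generated, then $r(M)\le\cost(M)$.
\end{lemma}

\begin{proof}
Let $X\subseteq G\times\NN$ span $M$ with respect to a family $(m_i)_{i\in\NN}$. After adding unused vectors to the family, we may assume that $m_1,\dots,m_q$ generate $M$. We take $X$ independent of the heights. Let $I=\{1,\dots,n\}$ with $n\ge q$, and put $X_n=X\cap E$.

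Consider the offset that is $-\tau$ on $X_n$, is $0$ on the remaining elements $(g,i)$ with $i\le q$, and is $\tau$ elsewhere. Suppose that $e_i\notin X_n$, and let $\tau\to\infty$. The past of $e_i$ eventually contains any given element of $X_n$. If $i>q$, it also eventually contains any given element of $G\times\{1,\dots,q\}$. Theorem~\ref{invariance} therefore gives
\[
r(M)\le\dens(X)+\sum_{i=1}^q\PP(e_i\text{ is not in the span of }X_n).
\]
The last sum tends to $0$ as $n\to\infty$.
\end{proof}

Now let $M$ be finitely presented. The kernel of $k[E]\to M$ is spanned by a family indexed by $G\times I'$, consisting of the translates of finitely many vectors. We call its members \emph{relators}. By \eqref{lipschitz}, there is a constant $C$ such that the heights of any two elements in the support of a relator differ by less than $C$.

Fix $T>C$ and let $u$ be uniform on $[0,T)$, independent of everything else. The numbers in $u+T\ZZ$ are called \emph{walls}. Adding a constant to $u$ does not change its law modulo $T$. Hence the position of the walls relative to the heights is invariant, jointly with the height differences. Almost surely no height is a wall. We write $w(e)$ for the highest wall below $H(e)$.

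\begin{lemma}\label{spanning}
Let $M$ be finitely presented, let $J\subseteq I$, and let $N$ be the submodule generated by $(m_j)_{j\in J}$. For every $\eps>0$, there is an invariant random subset $X\subseteq E$ whose span contains $N$ and such that
\[
\dens(X)\le r(M)-r(M/N)+\eps.
\]
\end{lemma}

\begin{proof}
Let $t$ be $0$ on $E_J$ and $T$ elsewhere. Let $B$ be the set of $e\in E_J$ that are not in the span of $P_t(e)$. The terms of $r_t(\rho)$ with $i\notin J$ add up to at least $r(\rho\mid J)=r(M/N)$. Thus, by Theorem~\ref{invariance},
\[
\dens(B)\le r(M)-r(M/N).
\]
In the rest of the proof, heights are taken without offset. The set $Z=\{e\in E:H(e)\le w(e)+C\}$ has density $C|I|/T$.

Let $e\in E_J\setminus(B\cup Z)$. There is a relation expressing $e$ in terms of lower elements of $E_J$ and elements of height less than $H(e)-T$, which is less than $w(e)$. Write this relation as a linear combination of relators. Discard the relators whose support lies entirely at heights at most $w(e)+C$. This does not change the coefficients above height $w(e)+C$, and what remains is supported above height $w(e)$. Hence $e$ lies in the span of $Z$ and finitely many elements of $E_J$ with heights in $(w(e),H(e))$.

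For $\gamma>0$, let $Y_\gamma$ be the set of $e\in E_J\setminus(B\cup Z)$ that are not in the span of $Z$ and the elements of $E_J$ with heights in $(w(e),H(e)-\gamma)$. We have shown that $Y_\gamma$ decreases to $\emptyset$ as $\gamma\to0$. By induction on $\lfloor(H(e)-w(e))/\gamma\rfloor$, every $e\in E_J$ lies in the span of $X=B\cup Z\cup Y_\gamma$. It remains to take $T$ large and then $\gamma$ small.
\end{proof}

\begin{proposition}\label{costrank}
If $M$ is finitely generated, then $\cost(M)=r(M)$.
\end{proposition}

\begin{proof}
The space of relations of $M$ has countable dimension. Imposing the members of a basis one at a time, we write $M$ as the limit of a sequence of finitely presented modules $M_n$ with the same generators. By dominated convergence, $r(M_n)\to r(M)$. Lemma~\ref{spanning} with $J=I$ gives $\cost(M)\le\cost(M_n)\le r(M_n)$. The opposite inequality is Lemma~\ref{lower}.
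\end{proof}

\subsection{Mean rank and \texorpdfstring{$L^2$}{L2}-dimension}
So far we have used Proposition~\ref{key} for small $s$. For large $s$, it produces finitely supported vectors that satisfy all the relations away from the walls.

\begin{proposition}\label{comparison}
If $k\subseteq\CC$ and $M$ is finitely presented, then $r(M)=\beta_0^G(M)$.
\end{proposition}

\begin{proof}
Let $A\colon\ell^2(E)\to\ell^2(G\times I')$ be the operator that evaluates a function on the relators. It is the transpose of the presentation matrix, so $\dim\ker A=\beta_0^G(M)$. A vector in $\ker A$ defines a $k$-linear map $M\to\CC$. Hence, if $X\subseteq E$ spans $M$, restriction to $X$ is injective on $\ker A$. By \eqref{nullity} and Lemma~\ref{spanning}, we get $\beta_0^G(M)\le r(M)$.

Say that a relator is \emph{broken} if its support has elements on both sides of some wall. Each relator is broken with probability at most $C/T$. Let $V$ be the space of $\psi\in\ell^2(E)$ such that $A\psi$ is supported on the broken relators. By \eqref{nullity},
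\begin{equation}\label{broken}
\dim V\le\beta_0^G(M)+C|I'|/T.
\end{equation}

Let $B$ be the set of $e\in E$ that are not in the span of $P(e)$, so that $\dens(B)=r(M)$. Apply Proposition~\ref{key} with $s=S=T$ and let $\eta\to0$. We find that, almost surely, for every $e\in B$ there is a finite set $F$ such that $e$ is not in the span of $P^{F,T}(e)$. Choose a $k$-linear map $f\colon M\to k$ that vanishes on $P^{F,T}(e)$ and has $f(e)=1$. Define $\psi\colon E\to k$ by
\[
\psi(x)=\begin{cases}f(x)&\text{if }H(x)<w(e)+T,\\0&\text{otherwise.}\end{cases}
\]
Then $\psi$ is finitely supported, and $e$ is the lowest element of its support. On the support of an unbroken relator, $\psi$ agrees either with $f$ or with $0$. Hence $\psi\in V$.

For $\gamma>0$, let $B_\gamma$ be the set of $e\in B$ for which there is a finitely supported $\psi\in V$ such that $\psi(e)=1$ and the rest of the support has heights in $(H(e)+\gamma,w(e)+T)$. We have shown that $B_\gamma$ increases to $B$ as $\gamma\to0$. By induction on $\lfloor(w(e)+T-H(e))/\gamma\rfloor$, for each $e\in B_\gamma$ there is a vector in $V$ whose restriction to $B_\gamma$ is $\delta_e$. Thus the restriction map $V\to\ell^2(B_\gamma)$ has dense image, and $\dim V\ge\dens(B_\gamma)$. Letting $\gamma\to0$ gives $\dim V\ge r(M)$. The result now follows from \eqref{broken} by letting $T\to\infty$.
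\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) By Proposition~\ref{costrank}, we may use either cost or mean rank. It is clear that $r(kG)=1$, and that $r$ is additive on direct sums if we use generators lying in the summands. Let $M_1\to M_2\to M_3\to0$ be exact. A spanning set of $M_2$ projects to one of $M_3$. The image of a spanning set of $M_1$, together with a lift of an independent spanning set of $M_3$, spans $M_2$. This gives the two required inequalities. The last assertion follows from Corollary~\ref{rules}(iii).

(ii) Let $(m_i)_{i\in\NN}$ generate $M$. For a finite set $J\subseteq\NN$, let $d_J(M)$ be the dimension of the $\UO(G)$-submodule of $\UO(G)\otimes_{kG}M$ generated by the $1\otimes m_j$ with $j\in J$. Then $\sup_Jd_J(M)=\beta_0^G(M)$. Write $M$ as the direct limit of a sequence of finitely presented modules $M'$, each generated by finitely many of the $m_i$, including those with $i\in J$. The kernels of the maps $\UO(G)^J\to\UO(G)\otimes M'$ increase to the corresponding kernel for $M$. Hence $d_J(M')$ decreases to $d_J(M)$. If $N'\le M'$ is generated by $(m_j)_{j\in J}$, then Proposition~\ref{comparison} gives
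\begin{equation}\label{image}
d_J(M')=\beta_0^G(M')-\beta_0^G(M'/N')=r(M')-r(M'/N').
\end{equation}

Suppose that $X\subseteq G\times\NN$ spans $M$, and let $\eps>0$. Let $X'$ be the part of $X$ that involves the generators of $M'$. If $M'$ is far enough along the sequence, the elements of $E_J$ outside the span of $X'$ in $M'$ have density less than $\eps$. Adding them to $X'$, we see that
\[
\cost(M')\le\dens(X)+\eps+\cost(M'/N').
\]
By \eqref{image} and Proposition~\ref{costrank}, $d_J(M)\le\dens(X)+\eps$. Every family that admits a spanning set generates $M$, so this proves $\beta_0^G(M)\le\cost(M)$.

Conversely, let $M_n$ be the submodule generated by $m_1,\dots,m_n$, with $M_0=0$, and put $c_n=d_{\{n\}}(M/M_{n-1})$. By additivity, $\sum_nc_n=\beta_0^G(M)$. Apply \eqref{image} and Lemma~\ref{spanning}, with $J=\{n\}$, to a finitely presented approximation of $M/M_{n-1}$. We obtain an invariant random set $X_n\subseteq G\times\NN$ of density at most $c_n+2^{-n}\eps$ whose span contains $M_n$ modulo $M_{n-1}$. Taking the $X_n$ independent, their union is invariant, spans $M$, and has density at most $\beta_0^G(M)+\eps$.
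\end{proof}

\begin{proof}[Proof of Corollaries~\ref{groupcost} and~\ref{thurston}]
Let $M$ be the augmentation ideal of $\QQ G$, with generators $y-1$ for $1\ne y\in G$. Since $G$ is infinite, $\beta_0^G(M)=1+b_1^{(2)}(G)$. A set $X$ of pairs $(g,y)$ spans $M$ if and only if the graph on $G$ with edges $\{g,gy\}$, for $(g,y)\in X$, is connected. Half the expected degree of this graph is at most $\dens(X)$. Hence Theorem~\ref{main}(ii) gives $\cost(G)\le1+b_1^{(2)}(G)$, and the opposite inequality is Gaboriau's \cite{Gab02}. Corollary~\ref{thurston} follows because $\ker\phi$ inherits the Haagerup property.
\end{proof}

\section{The Determinant Conjecture}\label{sec:det}

We now apply Corollary~\ref{rules} to entropy. We need a version of Szeg\H{o}'s theorem for invariant random orders. It belongs to Arveson's theory of subdiagonal algebras \cite{Arv67}; see also \cite{Aus24}. We include a short proof.

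\begin{lemma}\label{szego}
Let $Q\ge1$ be a bounded $G$-equivariant operator on $\ell^2(E)$, and put
\[
\Delta(e)=\min\{\langle Qv,v\rangle:v\in\delta_e+\ell^2(P(e))\}.
\]
Then $\sum_{i\in I}\EE\log\Delta(e_i)=\tr\log Q$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, put $Q_s=1+s(Q-1)$. Let $\Delta_s(e)$ be the corresponding minimum and $v_e$ the vector attaining it. Then $Q_sv_e$ is orthogonal to $\ell^2(P(e))$, and this space contains $v_x$ for every $x\in P(e)$. Hence
\[
W\delta_e=\Delta_s(e)^{-1/2}Q_s^{1/2}v_e
\]
defines an invariant random isometry $W$ of $\ell^2(E)$. By Section~\ref{sec:random}, $W$ is unitary. So $L=Q_s^{-1/2}W$ satisfies $LL^*=Q_s^{-1}$.

The compression of $Q_s$ to $\ell^2(P(e))$ is invertible, so $v_e$ depends smoothly on $s$. Its derivative lies in $\ell^2(P(e))$. Therefore
\[
\frac{d}{ds}\log\Delta_s(e)=\frac{\langle(Q-1)v_e,v_e\rangle}{\Delta_s(e)}=\langle L^*(Q-1)L\delta_e,\delta_e\rangle.
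\]
This quantity is bounded by $\|Q\|$, so we may differentiate under the expectation. We get
\[
\frac{d}{ds}\sum_{i\in I}\EE\log\Delta_s(e_i)=\tr\bigl((Q-1)Q_s^{-1}\bigr)=\frac d{ds}\tr\log Q_s.
\]
Both functions vanish at $s=0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{determinant}]
It suffices to show that $\int_{(0,\infty)}\log\lambda\,d\mu(\lambda)\ge0$, where $\mu$ is the spectral measure of a positive self-adjoint matrix $A\in\Mat_n(\ZZ G)$. The total mass of $\mu$ is $n$. We regard $A$ as a symmetric integer matrix indexed by $E=G\times\{1,\dots,n\}$, with finitely supported rows.

Let $(x_e)_{e\in E}$ be independent uniform variables on $\{1,\dots,N\}$, and let $y=Ax$. Consider the entropy polymatroid of the joint process $(x,y)$ on $E\sqcup E$. Each $y_e$ is a function of finitely many coordinates of $x$. So, by Corollary~\ref{rules}(ii), the mean rank of this polymatroid equals that of $x$, which is $n\log N$. Corollary~\ref{rules}(i) now gives
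\begin{equation}\label{entropy}
n\log N\le\sum_{i=1}^n\EE\Ent\bigl(y_{e_i}\mid y_{P(e_i)}\bigr)+\sum_{i=1}^n\EE\Ent\bigl(x_{e_i}\mid y,\,x_{P(e_i)}\bigr).
\end{equation}
Here the entropies are computed for fixed heights, and $\EE$ averages over the heights.

Let $M$ be the $\QQ G$-module presented by the rows of $A$. If $e$ lies in the span of $P(e)$ in $M$, then $x_e$ is a finite linear combination of coordinates of $y$ and of $x_{P(e)}$. Hence the second sum in \eqref{entropy} is at most $r(M)\log N$. By Proposition~\ref{comparison}, $r(M)=\mu(\{0\})$.

For the first sum, put $Q=1+N^2A^2$. Let $v\in\delta_e+\ell^2(P(e))$ be real and finitely supported, and let $\theta$ be an independent uniform variable on $[0,1]$. Since $y_e$ is integer-valued, its conditional entropy given the other $y_z$ with $v(z)\ne0$ equals the conditional differential entropy of $\theta+\sum_zv(z)y_z$. This variable has variance
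\[
\frac1{12}+\frac{N^2-1}{12}\|Av\|^2\le\frac1{12}\langle Qv,v\rangle.
\]
Conditioning does not increase entropy, and a variable of variance $\sigma^2$ has differential entropy at most $\frac12\log(2\pi\mathrm e\sigma^2)\le\frac12\log(24\sigma^2)$. The matrix $Q$ is real, so taking the infimum over $v$ gives
\[
\Ent\bigl(y_e\mid y_{P(e)}\bigr)\le\tfrac12\log\bigl(2\Delta(e)\bigr).
\]

By Lemma~\ref{szego}, inequality \eqref{entropy} therefore implies
\[
\bigl(n-\mu(\{0\})\bigr)\log N\le\frac n2\log2+\frac12\int_{(0,\infty)}\log(1+N^2\lambda^2)\,d\mu(\lambda).
\]
Equivalently, $\int_{(0,\infty)}\log(N^{-2}+\lambda^2)\,d\mu(\lambda)\ge-n\log2$. Letting $N\to\infty$ and using monotone convergence, we get
\[
\int_{(0,\infty)}\log\lambda\,d\mu(\lambda)\ge-\frac n2\log2.
\]
Replacing $A$ by $A^q$ multiplies the left-hand side by $q$ and leaves the right-hand side unchanged. Letting $q\to\infty$ completes the proof.
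\end{proof}

\section{Additional applications}\label{sec:applications}

\subsection{Group algebras}

\begin{proof}[Proof of Corollary~\ref{algebra}]
(i) It suffices to show that every surjective endomorphism of $(kG)^n$ is injective. The images $m_1,\dots,m_n$ of the standard basis generate $(kG)^n$, which has mean rank $n$. By Corollary~\ref{rules}(iii), the vectors $gm_i$ are linearly independent, as required.

(ii) Extending scalars preserves linear dependence and independence, so $r(\CC\otimes_kM)=r(M)$ for every embedding. Now apply Proposition~\ref{costrank} and Theorem~\ref{main}(ii).

(iii) Let $(m_i)$ generate $M$ and let $(v_j)$ be a basis of $V$. Consider the polymatroid of the family consisting of the subspaces $m_i\otimes V$ and the lines $k(m_i\otimes v_j)$ in $M\otimes_kV$. Each of these two subfamilies generates it. Since $g(m_i\otimes V)=gm_i\otimes V$, the first has mean rank $\dim_kV\cdot r(M)$. The second has mean rank $r(M\otimes_kV)$. The claim follows from Corollary~\ref{rules}(ii) and Proposition~\ref{costrank}.

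(iv) The module is generated by the vectors $yL-L$, where $y$ runs over a finite generating set of $G$. Their translates are the edges of a graph on $G/L$. Over any field, an edge lies in the span of a set of edges if and only if its endpoints are connected by that set. Hence the mean rank does not depend on $k$.
\end{proof}

\subsection{Surjunctivity and Bernoulli shifts}
For an invariant process $x$ with finitely many values, write $r(x)$ for the mean rank of its entropy polymatroid.

\begin{proof}[Proof of Theorem~\ref{dynamics}]
(i) Let $f\colon\mathcal A^G\to\mathcal A^G$ be an injective continuous $G$-map. Let $x$ be uniformly distributed on $\mathcal A^G$ and put $y=f(x)$. By compactness, $f$ is a homeomorphism onto its image. So each coordinate of either process is a function of finitely many coordinates of the other. By Corollary~\ref{rules}(ii),
\[
r(y)=r(x,y)=r(x)=\log|\mathcal A|.
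\]
By Corollary~\ref{rules}(iii), every finite marginal of $y$ is uniform. Hence the image of $f$ is dense. It is also closed, so $f$ is surjective.

(ii) Let $x$ and $y$ be the two Bernoulli processes, realized on one probability space by means of the isomorphism. Given $\eps>0$, choose a finite set $F\subseteq G$ with $\Ent(x_1\mid y_F)<\eps$. Approximate $y_1$ in probability by a function $y_1'$ of finitely many coordinates of $x$, with values in the same finite set. Its translates form a process $y'$. If the approximation is good enough, then $\Ent(x_1\mid y'_F)<\eps$ and $\Ent(y'_1)<\Ent(y_1)+\eps$. By Corollary~\ref{rules}(ii) and (i),
\[
\Ent(x_1)=r(x)=r(x,y')\le r(y')+\eps\le\Ent(y_1)+2\eps.
\]
Thus $\Ent(x_1)\le\Ent(y_1)$, and the opposite inequality follows by symmetry.
\end{proof}

For a locally indicable group and $k\subseteq\CC$, the $L^2$-dimension of a finitely presented module is an integer \cite{JL20}. Theorem~\ref{main} provides a candidate for the corresponding rank function in positive characteristic. A positive answer to the following question would embed $kG$ in a division ring.

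\begin{problem}
Let $G$ be a locally indicable group with the Haagerup property and let $k$ be a field of positive characteristic. Is the cost of every finitely presented $kG$-module an integer?
\end{problem}

\begin{thebibliography}{CCJJV01}

\bibitem[AW90]{AW90} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990).

\bibitem[AMR21]{AMR21} A. Alpeev, T. Meyerovitch and S. Ryu, \emph{Predictability, topological entropy, and invariant random orders}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem[Arv67]{Arv67} W. Arveson, \emph{Analyticity in operator algebras}, Amer. J. Math. 89 (1967).

\bibitem[Aus24]{Aus24} T. Austin, \emph{Entropy and determinants for unitary representations}, preprint, 2024.

\bibitem[BJ22]{BJ22} J. Boschheidgen and A. Jaikin-Zapirain, \emph{Twisted $L^2$-Betti numbers of sofic groups}, preprint, 2022.

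\bibitem[Bow10]{Bow10} L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CCJJV01]{CCJJV01} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \emph{Groups with the Haagerup property}, Progress in Mathematics 197, Birkh\"auser, 2001.

\bibitem[DS26]{DS26} M. Donoso-Echenique and E. Silva, \emph{The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups}, arXiv:2610.29502.

\bibitem[ES04]{ES04} G. Elek and E. Szab\'o, \emph{Sofic groups and direct finiteness}, J. Algebra 280 (2004).

\bibitem[ES05]{ES05} G. Elek and E. Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

\bibitem[Far03]{Far03} D. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003).

\bibitem[FGS26]{FGS26} S. P. Fisher, G. Gardam and P. S\'anchez-Peralta, \emph{Stable finiteness and combination theorems for Hughes-free embeddings}, arXiv:2611.34571.

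\bibitem[FL19]{FL19} S. Friedl and W. L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem[Gab00]{Gab00} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000).

\bibitem[Gab02]{Gab02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. 95 (2002).

\bibitem[Gro99]{Gro99} M. Gromov, \emph{Endomorphisms of symbolic algebraic varieties}, J. Eur. Math. Soc. 1 (1999).

\bibitem[Hay16]{Hay16} B. Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. 26 (2016).

\bibitem[HP20]{HP20} T. Hutchcroft and G. Pete, \emph{Kazhdan groups have cost 1}, Invent. Math. 221 (2020).

\bibitem[Jai19]{Jai19} A. Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. 29 (2019).

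\bibitem[JKS26]{JKS26} A. Jaikin-Zapirain, M. Kudlinska and P. S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem[JL20]{JL20} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

\bibitem[Kie75]{Kie75} J. C. Kieffer, \emph{A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space}, Ann. Probab. 3 (1975).

\bibitem[KS24]{KS24} D. Kielak and B. Sun, \emph{Agrarian and $\ell^2$-Betti numbers of locally indicable groups, with a twist}, Math. Ann. 390 (2024).

\bibitem[KRU11]{KRU11} S. Kudekar, T. Richardson and R. Urbanke, \emph{Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC}, IEEE Trans. Inform. Theory 57 (2011).

\bibitem[L\"uc02]{Luc02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

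\bibitem[L\"uc18]{Luc18} W. L\"uck, \emph{Twisting $L^2$-invariants with finite-dimensional representations}, J. Topol. Anal. 10 (2018).

\bibitem[LPS06]{LPS06} R. Lyons, Y. Peres and O. Schramm, \emph{Minimal spanning forests}, Ann. Probab. 34 (2006).

\bibitem[MD26]{MD26} N. Mghirbi and S. Douglas, \emph{Group algebras that are domains but embed in no division ring}, arXiv:2611.36189.

\bibitem[NR97]{NR97} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. 1 (1997).

\bibitem[Wei00]{Wei00} B. Weiss, \emph{Sofic groups and dynamical systems}, Sankhy\=a Ser. A 62 (2000).

\end{thebibliography}

\end{document}
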